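# On Lower and Upper Bounds in Preconditioned Quadratic Optimization

Claude

*Autonomous unpublished manuscript*

## A Subquadratic Inversion Matrix for Every Sparse System

## Abstract

We study how stored information about a $d\times d$ matrix $A$ reduces the number of products with $A$ needed to solve $Ax=b$. Using exact integer arithmetic, we construct approximate inverses whose size and cost depend only polylogarithmically on the condition number $Q$. No spectral or combinatorial structure is assumed. The contributions are the following.

- For every $T\le d$, every nonsingular integer matrix has an approximate inverse that is stored in $\tilde O(d^2/T)$ bits and applied with $O(T)$ products.
- Consequently, after polynomial-time set-up, a real system with $\tilde O(d)$ nonzero entries can be solved for any right-hand side in $\tilde O(d^{3/2})$ bit operations. To our knowledge, no subquadratic bound was known.
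- A variant has set-up time $\tilde O(d^2)$ and solves each system in $\tilde O(d^{1.626})$ bit operations.
- For general matrices accessed through products $Aq$, the trade-off is optimal up to logarithmic factors.
- For positive definite matrices with $Q\le d^2$, storing $d^2/Q$ bits cannot improve on $\sqrt Q$ products by more than logarithmic factors.

# 1. Introduction

## 1.1 Motivation

Minimizing a strongly convex quadratic $\frac12x^\top Ax-b^\top x$ amounts to solving $Ax=b$. If $A$ is available only through products, then $O(\sqrt Q\ln(1/\epsilon))$ of them suffice. In high dimension this cannot be improved [NY83, BHSW20, DEM26].

In practice one lowers the count by preconditioning. Arjevani's thesis [Arj14] models this with an *inversion matrix*, an approximate inverse of $A$ applied at every step. Newton's method uses the exact inverse. At the other extreme, the thesis proves lower bounds for scalar and diagonal inversion matrices, and [AS16] treats oblivious methods. The thesis leaves the ground in between open. How should the work be divided between an approximate inverse and the iterations? Can a compact inversion matrix, for example a block diagonal one, remove the dependence on $Q$?

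The question is sharpest for sparse matrices. Suppose that $A$ has $\tilde O(d)$ nonzero entries and polynomial condition number, and that we may study it at length before $b$ arrives. Storing the inverse gives $\tilde O(d^2)$ time per system. Kelner [Kel26] recently attained the same bit complexity with no set-up at all, and [LNY25] gives a polynomial-time solver in nearly linear space. Faster solvers are known under structural assumptions, such as diagonal dominance [ST14] or small separators [LRT79].

Over finite fields, block Krylov methods apply the inverse of a sparse matrix in $\tilde O(d^{3/2})$ operations [EGGSV07]. Over the reals, Krylov bases can be exponentially ill-conditioned. Peng and Vempala [PV21] and Nie [Nie22] cope with this by carrying long numbers, which makes the stored operator at least quadratic in size. We show that the exponent $3/2$ can nevertheless be reached over the reals, counting bit operations.

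## 1.2 Case Study: Dividing from the Right

Suppose we want $1/21$ to four decimal places. The remainder of $10^4$ modulo $21$ is $4$, so $y=9996/21$ is an integer. Since $21\equiv1\pmod{10}$, its digits can be read from the right, with no trial division:

$$9996-6\cdot21=9870,\qquad 987-7\cdot21=840,\qquad 84-4\cdot21=0 .$$

Hence $y=476$, and $1/21\approx0.0476$.

The same works for an integer matrix $B$ that is congruent to the identity modulo the base. Let $\Lambda$ be a large integer. Suppose we know a vector $e$, much smaller than $\Lambda$, with $\Lambda b-e\in B\mathbb Z^d$. Then $B^{-1}(\Lambda b-e)/\Lambda$ approximates $B^{-1}b$, and it costs one product with $B$ per digit. Conditioning affects only the number of digits.

The difficulty is to find the remainder $e$. It represents a class in $\mathbb Z^d/B\mathbb Z^d$, a group of order $2^{\tilde O(d)}$. We will show that about $d/T$ sparse vectors, with coefficients of $O(T)$ digits, suffice to represent these remainders. Finding the coefficients then takes one matrix of order $d/T$.

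## 1.3 Organization and Contributions

Chapter 2 defines the model and recalls exact division, which is due to Dixon [Dix82].

Chapter 3 proves the lower bounds. Stored information is removed by solving many systems and taking a union bound, in the spirit of Yao [Yao90]. The passage from integer to Gaussian queries is related to [GLWYZ25]. The positive definite case builds on the corner argument of [BHSW20].

Chapter 4 contains the main result, Theorem 3, and can be read directly after Chapter 2. Its new ingredient is Lemma 4, an integer counterpart of the block projections of [EGGSV07] that holds for every matrix. The variant with fast set-up uses baby steps and giant steps as in [KV04], and a random perturbation in the spirit of [EGV00]. We claim no priority for the general idea of reaching approximate real solutions through exact modular arithmetic; see [LNY25, Kel26].

Chapter 5 lists what remains open. The published results that we use are stated in Appendix A.

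# 2. Inversion Schemes

## 2.1 Framework

Norms are Euclidean or spectral unless marked otherwise. Let $d\ge2$, and let $M\ge4$ be a power of two. A nonsingular integer matrix $A$ is *$M$-bounded* if $d$, all $|A_{ij}|$ and $\|A^{-1}\|$ are at most $M$. An integer vector $b$ is *admissible* if $\|b\|_\infty\le M$. An *$\epsilon$-solution* is a vector $x$ with $\|Ax-b\|\le\epsilon\|b\|$. The notation $\tilde O$ hides powers of $\log M$.

An *$(S,T)$-scheme* for a class of matrices has two parts.

- The *set-up* sees $A$ and writes a string of $S$ bits.
- The *solver* sees the string and an admissible $b$. It makes $T$ adaptive queries $q\mapsto Aq$, with integer vectors $q$ of $O(\log M)$-bit entries, and outputs $x$.

Both parts may share random coins. For each $A$ in the class, with probability at least $2/3$, the solver must return an $\epsilon$-solution for all admissible $b$. The lower bounds allow unlimited computation. The limit on the entries of $q$ is necessary, since one product with huge entries would reveal an integer matrix entirely.

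## 2.2 Exact Division

**Lemma 1.** *Let $\beta\ge4$ be a power of two. Let $B\equiv I\pmod\beta$ have absolute row sums at most $\Gamma$, where $2\le\Gamma\le\beta^3$. For $r\in\mathbb Z^d$ put*

$$r_0=r,\qquad \xi_j=r_j\bmod\beta,\qquad r_{j+1}=(r_j-B\xi_j)/\beta .$$

*Then the $r_j$ are integer vectors, and*

$$r=B\sum_{j<t}\beta^j\xi_j+\beta^tr_t,\qquad \big\|r_t-\lfloor r/\beta^t\rfloor\big\|_\infty\le2\Gamma. \tag{1}$$

*Thus $B^{-1}r\bmod\beta^t$ is computed with $t$ products by vectors in $[0,\beta)^d$ and $O(dt)$ operations on $O(\log\beta)$-bit numbers.*

**Proof.** Integrality follows from $B\xi_j\equiv r_j\pmod\beta$, and the identity telescopes. Let $\delta_j$ be the $j$-th digit vector of $r$, and put $c_j=r_j-\lfloor r/\beta^j\rfloor$. Then $c_0=0$ and $c_{j+1}=(\delta_j+c_j-B\xi_j)/\beta$, so $\|c_j\|_\infty\le2\Gamma$ by induction. Each step needs only $\delta_j$ and $c_j$. ∎

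# 3. Lower Bounds on the Iteration Complexity of Inversion Schemes

In this chapter $d$ is large, and $M$ is the least power of two above $d^C$ for a sufficiently large absolute constant $C$. The constant $c>0$ depends only on the constant in the length of the queries. We first show that exact integer products reveal little more than real products with a Gaussian matrix.

## 3.1 Reduction to Gaussian Matrices

Let $G$ be a $d\times d$ standard Gaussian matrix, and put $\sigma=d^{30}$ and $\eta=d^6$. Given $G$, draw the entries of an integer matrix $Z$ independently, with

$$\Pr[Z_{ij}=z]\propto\exp\big(-\pi(z-\sigma G_{ij})^2/\eta^2\big).$$

By (A2) and the Gaussian tails of this law, with probability $1-o(1)$,

$$\|G\|\le3\sqrt d,\qquad\|G^{-1}\|\le d,\qquad\|Z-\sigma G\|\le d^8. \tag{2}$$

A *small query* is a right product $Zq$ or a left product $Z^\top q$, with $q$ integer and $\|q\|_\infty\le d$. Expansion in base $d$ turns a product with $O(\log d)$-bit entries into $O(1)$ small queries.

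Fix a deterministic adaptive procedure, and suppose it has made $t$ small queries. Let $\mathcal L_R$ be the lattice generated by the integer vectors $v$ with $\|v\|_\infty\le2d^2$ that are orthogonal to all right queries so far. Let $V_R$ be its orthogonal complement. Define $\mathcal L_L$ and $V_L$ in the same way from the left queries.

Let $\mathcal L$ be the lattice generated by the matrices $uv^\top$ with $u\in\mathcal L_L$ and $v\in\mathcal L_R$. The *state* is the list of queries together with the coset $Z+\mathcal L$. The *corner* is the block of $G$ between $V_L^\perp$ and $V_R^\perp$, that is, the projection of $G$ onto the span of $\mathcal L$.

**Lemma 2.** *The spaces $V_L$ and $V_R$ increase with $t$ and have dimension at most $2t$. The state determines all answers and all earlier states. Given the state and the part of $G$ outside the corner, the corner has density at most $1+5/d^2$ with respect to the standard Gaussian law.*

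**Proof.** The lattices decrease with $t$, and adding an element of $\mathcal L$ to $Z$ changes no answer. So a given state is reached exactly when $Z$ lies in its coset.

Suppose $\dim V_R>2t$. Then there is a set of $2t+1$ coordinates that supports no nonzero vector of $\mathcal L_R$. Put $\rho=2d^2$. There are $(\rho+1)^{2t+1}$ vectors with entries in $\{0,\dots,\rho\}$ supported on this set. Their inner products with the right queries take at most $(\rho^2+1)^t$ values. Two of them therefore agree, and their difference is a nonzero vector of $\mathcal L_R$, a contradiction. The same argument applies to $V_L$.

The lattice $\mathcal L$ is generated by matrices of Frobenius norm at most $4d^5$. We have

$$\Pr[Z\in z+\mathcal L\mid G]=\frac{\sum_{v\in z+\mathcal L}e^{-\pi\|v-\sigma G\|_F^2/\eta^2}}{\sum_{v\in\mathbb Z^{d\times d}}e^{-\pi\|v-\sigma G\|_F^2/\eta^2}} .$$

Apply (A1) with $\delta=d^{-2}$ to both sums. Each is within a factor $1\pm\delta$ of a quantity that does not depend on the corner. By Bayes' rule the conditional density is at most $((1+\delta)/(1-\delta))^2\le1+5\delta$. ∎

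## 3.2 General Matrices

**Theorem 1.** *Every $(S,T)$-scheme for $M$-bounded matrices with $\epsilon=1/10$ satisfies*

$$(T+1)(S+d)\ge c\,d^2 .$$

**Proof.** Take $A=Z$, which is $M$-bounded when (2) holds. Fix the coins so that, with probability at least $1/2$, (2) holds and the scheme is correct.

Let $n=\lceil(S+2)/(c_0d)\rceil$, with $c_0$ from (A4). Solving for $b=e_1,\dots,e_n$ takes $t=O(nT)$ small queries, all on the right. It suffices to prove $2t+n>\lfloor d/8\rfloor$, so assume otherwise.

Run the solver with an arbitrary fixed string, obtaining $x_1,\dots,x_n$. Extend an orthonormal basis of $V_R$ as that space grows. At the end, extend it to a basis of a space $V$ of dimension $\lfloor d/8\rfloor$ that contains all $x_j$.

Each new batch of basis vectors is determined by the preceding state. By Lemma 2, the images of the basis vectors under $G$ have joint density at most $(1+5/d^2)^d\le2$ with respect to independent Gaussian vectors. If $\Pi$ is the projector onto $GV$, then (A4) gives

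$$\Pr\Big[\sum_{j\le n}\|\Pi e_j\|^2\ge n/2\Big]\le2e^{-c_0dn}.$$

Now suppose that (2) holds and the string is the correct one. Then $\|x_j\|\le3d/\sigma$, so $\|\sigma Gx_j-e_j\|\le1/5$ and the event above occurs. A union bound over strings gives $1/2\le2^{S+1}e^{-(S+2)}$, which is false. ∎

## 3.3 Positive Definite Matrices

**Theorem 2.** *Every $(S,T)$-scheme with $\epsilon=1/M$ for symmetric positive definite $M$-bounded matrices of condition number at most $Q$ satisfies*

$$T+1\ge\frac c{\log d}\,\min\Big\{\sqrt Q,\ \frac d{\sqrt{S+1}}\Big\}.$$

**Proof.** Let $n=\lceil C_1\max\{\sqrt{S+1},\,d/\sqrt Q\}\rceil$ for a large constant $C_1$. We may assume $n\le d/8$, since otherwise the claim is trivial. Put $\mu=c_1n^2/d$, with $c_1$ from (A2), and

$$A=ZZ^\top+\lceil\sigma^2\mu\rceil I .$$

Under (2), this matrix is $M$-bounded and has condition number at most $12d/\mu\le Q$. A product with $A$ costs $O(1)$ small queries. In what follows, we abort any run in which a number leaves the range it has under (2) and a correct string.

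*Finding the low eigenvectors.* Let $\Omega$ be an independent $d\times2n$ Gaussian matrix. Let $\Omega_1$ be its coordinates along the $n$ lowest eigenvectors of $GG^\top$. By (A2), with probability at least $0.9$ all of the following hold:

- the bounds (2);
- the $(n+1)$-st smallest eigenvalue of $GG^\top$ is at least $8\mu$;
- $\|\Omega\|\le3\sqrt d$ and $\sigma_{\min}(\Omega_1)\ge1$.

Fix the coins so that, with probability at least $1/2$, these hold and the scheme is correct.

Put $\Phi=\mu(GG^\top+\mu I)^{-1}$, so that $\|\Phi\|\le1$. By (2), $\|\sigma^2\mu A^{-1}-\Phi\|\le d^{-19}$. After scaling and rounding the right-hand side, one call to the solver therefore applies $\Phi$ to a vector of norm at most $4\sqrt d$ with error at most $d^{-10}$.

Let $J=\lceil3\log_2d\rceil$. Using $t=O(nT\log d)$ small queries we obtain a matrix $X$ with $\|X-\Phi^J\Omega\|\le d^{-9}$. It suffices to prove $t>d/16$, so assume otherwise.

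Let $v$ be a unit eigenvector of $GG^\top$ with eigenvalue at most $\mu$. Its eigenvalue under $\Phi$ is at least $1/2$. Beyond the $n$ lowest eigenvectors, the eigenvalues of $\Phi$ are at most $1/9$. Choose $y$ with $\|y\|\le1$ such that $\Omega y$ projects to $v$ on the $n$ lowest eigenvectors. Considering $Xy$ gives

$$\operatorname{dist}(v,\operatorname{range}X)\le2^J\big(3\sqrt d\,9^{-J}+d^{-9}\big)\le d^{-4}.$$

Put $V=V_L+\operatorname{range}X$. Split an arbitrary vector $x$ at the eigenvalue $\mu$, and use $\|x\|\le d\|G^\top x\|$ and $\mu\le d$. This yields

$$\operatorname{dist}(x,V)\le d^{-7/2}\|x\|+\frac{\|G^\top x\|}{\sqrt\mu}\le\frac{2\|G^\top x\|}{\sqrt\mu}\qquad\text{for all }x. \tag{3}$$

*Inequality (3) is unlikely.* Fix $\Omega$ and an arbitrary string. Condition on the final state and on $G$ outside the corner. By Lemma 2 we may treat the corner as Gaussian, at the cost of a factor $2$.

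Expose $G^\top$ on $V$. Then put $V'=V_R+G^\top V$ and expose $G$ on $V'$. The block of $G$ between $V^\perp$ and $V'^\perp$ is still standard Gaussian, and $\dim V'\le4t+2n\le d/2$.

For $x\perp GV'$, let $x'$ be the component of $x$ orthogonal to $V$. Since $G^\top x\perp V'$ and $G^\top V\subseteq V'$,

$$G^\top x=P_{V'^\perp}G^\top x' .$$

As $G$ is invertible, $x'$ determines $x$. So $x'$ ranges over a subspace of $V^\perp$ of dimension $d-\dim V'$, which is determined by the exposed data. On that subspace the map $x'\mapsto G^\top x$ is a square standard Gaussian matrix.

Inequality (3) says that its least singular value is at least $\sqrt\mu/2$. By (A3) this has probability at most $e^{-d\mu/16}$. A union bound over strings gives $1/2\le2^{S+1}e^{-c_1n^2/16}$, which is false for large $C_1$. ∎

## 3.4 Is This Lower Bound Tight?

Theorem 2 covers any preconditioner described by at most $d^2/Q$ bits, however it is computed and used. This includes block diagonal inversion matrices with $O(\log d)$-bit entries and blocks of order $O(d/(Q\log d))$. In this range it confirms the expectation of [Arj14], up to logarithmic factors.

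The next chapter shows that larger strings do help. It attains Theorem 1 up to logarithmic factors for every $T$. For positive definite matrices a gap remains: the storage needed to beat $\sqrt Q$ products lies between roughly $d^2/Q$ and $d^2/\sqrt Q$.

# 4. Designing Inversion Matrices Using Sparse Generators

**Theorem 3.** *Let $A$ be $M$-bounded, and let $1\le T\le d$ be an integer. There is a rational matrix $N$ with $\|AN-I\|\le1/M$ and a string of*

$$O\big((d^2/T+d\log d)\log M\big)$$

*bits with the following property. Given the string, $Nb$ can be computed exactly for every admissible $b$, using $O(T)$ products of $A$ with vectors of $O(\log M)$-bit integers and $\tilde O(dT+d^2/T)$ further bit operations.*

*If $T\ge\sqrt d$, the string can be computed from $A$ in expected polynomial time.*

The matrix $N$ is a fixed linear operator. Up to sign it is an inversion matrix in the sense of [Arj14], and for $\|AN-I\|\le1/M$ the iteration matrix $I-NA$ has spectral radius at most $1/M$.

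**Corollary 1.** *Let $A$ be a real $d\times d$ matrix with $m$ nonzero entries and condition number at most $Q$, and let $0<\epsilon<1$. Suppress powers of $\log(dQ/\epsilon)$. After expected polynomial-time set-up, $\tilde O(m+d^{3/2})$ stored bits suffice to find an $\epsilon$-solution for any real $b$ in $\tilde O(m\sqrt d)$ bit operations. With unrestricted set-up, both bounds become $\tilde O(d\sqrt m)$.*

**Proof.** Scale $A$ and $b$ so that the largest entry of each has modulus $\lceil8dQ/\epsilon\rceil$, and round to integers. The rounding errors satisfy $\|\delta A\|\,\|A^{-1}\|\le\epsilon/16$ and $\|\delta b\|\le\epsilon\|b\|/16$. An $\epsilon/2$-solution of the rounded system is therefore an $\epsilon$-solution of the scaled one. Apply Theorem 3 with $M=\operatorname{poly}(dQ/\epsilon)$, taking $T=\lceil\sqrt d\rceil$ or $T=\lceil d/\sqrt m\rceil$. ∎

Theorem 1 implies $S+dT=\Omega(d^{3/2})$. So for general matrices, no scheme that uses only products $Aq$ can improve the exponent $3/2$.

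## 4.1 Definitions

Put

$$\beta=M^4,\qquad B=I+\beta A,\qquad R=\beta^{2T}.$$

The absolute row and column sums of $B$ are at most $\beta^2\le R$. Hence $|\det B|\le\beta^{2d}=R^{d/T}$. Also $\|B^{-1}\|\le2M^{-3}$.

The group $\mathbb Z^d/B\mathbb Z^d$ has order $|\det B|$. A *character* is a vector $\chi\in B^{-\top}\mathbb Z^d$. It acts on the group by $z\mapsto\langle z,\chi\rangle\bmod1$, and every homomorphism to $\mathbb R/\mathbb Z$ arises in this way. The *order* of $\chi$ is the least common denominator of its entries.

For an integer $d\times k$ matrix $W$, the *relation lattice* and its dual are

$$\mathcal R_W=\{c\in\mathbb Z^k:Wc\in B\mathbb Z^d\},\qquad\mathcal R_W^*=\mathbb Z^k+W^\top B^{-\top}\mathbb Z^d .$$

## 4.2 Sparse Generators

Call a real number *simple* if it is within $R^{-7}$ of a fraction with denominator at most $R$. We first show that a character of large order can be detected on a few coordinates.

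**Lemma 3.** *If a character $\chi$ has order greater than $R^3$, then there is $w\in\{0,1\}^d$, with at most $3\log_2R+1$ ones, such that $\langle w,\chi\rangle$ is not simple. It can be found in expected polynomial time.*

**Proof.** If some $\chi_i$ is not simple, take $w=e_i$. Otherwise choose fractions $r_i$, with denominators at most $R$, such that $|\chi_i-r_i|\le R^{-7}$. Continued fractions find these.

Suppose the $r_i$ had a common denominator $o\le R^3$. The entries of $B^\top(\chi-r)$ would be multiples of $1/o$ of modulus at most $R^{-6}$, and hence zero. This would give $\chi=r$, contradicting the order of $\chi$.

So we can choose indices one at a time, each increasing the least common denominator of the chosen $r_i$, until it first exceeds $R^3$. Each choice at least doubles it. We obtain a set $\mathcal I$ of at most $3\log_2R+1$ indices, with least common denominator $\nu\in(R^3,R^4]$.

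Let $w$ indicate a uniformly random subset of $\mathcal I$, and let $\nu_w$ be the denominator of $\langle w,r\rangle$. It divides $\nu$.

Let $p^e$ be a maximal prime power dividing $\nu$, and choose $i\in\mathcal I$ for which $p^e$ divides the denominator of $r_i$. Flipping $w_i$ changes the sum by $r_i$. So at least one of the two sums has a denominator divisible by $p^e$. It follows that $\mathbb E\log\nu_w\ge\frac12\log\nu$. Hence $\nu_w>\nu^{1/3}>R$ with probability at least $1/4$.

For such a $w$, the fraction $\langle w,r\rangle$ is at least $R^{-5}$ away from every fraction with denominator at most $R$. It differs from $\langle w,\chi\rangle$ by at most $|\mathcal I|R^{-7}$. So $\langle w,\chi\rangle$ is not simple. ∎

The next lemma is the heart of the construction. A few sparse vectors generate the group up to a small multiplier, and they do so with short coefficients.

**Lemma 4.** *There are a matrix $W\in\{0,1\}^{d\times k}$, with $k\le d/T$ and $O(d\log M)$ ones, and a positive integer $s\le R^3$, such that:*

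1. $s\mathbb Z^d\subseteq W\mathbb Z^k+B\mathbb Z^d$;
2. *$\mathcal R_W$ has a basis of vectors of length at most $R^{11}$.*

*If $T\ge\sqrt d$, then $W$, $s$ and the basis can be found in expected polynomial time.*

**Proof.** Start with no columns. Call a character $\chi$ *missed* if its order exceeds $R^3$ and every current column $w_j$ satisfies

$$\operatorname{dist}(\langle w_j,\chi\rangle,\mathbb Z)\le R^{-9}.$$

While there is a missed character, append the vector $w$ given by Lemma 3.

*The process stops.* We claim that $\mathcal R_W$ never contains a nonzero vector with entries in $[-R,R]$. Given the claim, the combinations of the columns with coefficients in $\{0,\dots,R\}$ are distinct in the group. Hence $R^k\le|\det B|$, and $k\le d/T$.

We prove the claim by induction. Suppose that after appending $w$,

$$c_0w+\sum_jc_jw_j\in B\mathbb Z^d,\qquad|c_0|,|c_j|\le R .$$

If $c_0=0$, the relation is trivial by induction. Otherwise, pair it with the missed character $\chi$. There are at most $d\le R$ earlier columns, so

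$$\operatorname{dist}(c_0\langle w,\chi\rangle,\mathbb Z)\le d\cdot R\cdot R^{-9}\le R^{-7}.$$

Then $\langle w,\chi\rangle$ is simple, a contradiction. This proves the claim. The number of ones in $W$ is at most $k(3\log_2R+1)=O(d\log M)$.

*Property 1.* Let $s$ be the exponent of the finite abelian group $\mathbb Z^d/(W\mathbb Z^k+B\mathbb Z^d)$. This group has a character $\chi$ of order $s$, and $W^\top\chi$ is integral. If $s>R^3$, then $\chi$ is missed. So at termination $s\le R^3$.

*Property 2.* Suppose $\theta=W^\top\chi-a$, with $a\in\mathbb Z^k$, is a nonzero vector of $\mathcal R_W^*$ of length at most $R^{-9}$. Its entries are multiples of the reciprocal of the order of $\chi$. So that order exceeds $R^3$, and $\chi$ is missed.

At termination, therefore, $\lambda_1(\mathcal R_W^*)>R^{-9}$. By (A5), $\mathcal R_W$ has a basis of length at most $k^2R^9\le R^{11}$.

*Running time.* If $T\ge\sqrt d$, then $k\le T$, so $2^k\le R$. Look for missed characters only in the two ways just described. Compute $s$ and a character of order $s$ from a Smith form. Compute a short vector $\theta$ by applying LLL to $\mathcal R_W^*$, and recover $\chi$ by solving a linear Diophantine system.

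Stop when $s\le R^3$ and the first LLL vector is longer than $R^{-9}$. Then $\lambda_1(\mathcal R_W^*)>2^{-k/2}R^{-9}$. By (A5), an LLL basis of $\mathcal R_W$ has length at most $k2^kR^9\le R^{11}$. ∎

## 4.3 The Inversion Matrix

Apply Lemma 4 to $B$, obtaining $W$ and $s$. Apply it also to $B^\top$, obtaining $U\in\{0,1\}^{d\times k'}$ and $s'$. Put $\Lambda=ss'R^{28}\le R^{34}$.

**Lemma 5.** *There is an integer $k\times k'$ matrix $K$, with entries at most $R^{24}$ in modulus, such that*

$$Y=B^{-1}\big(\Lambda I-WKU^\top B^{-1}\big)$$

*is an integer matrix. Given the data of Lemma 4, $K$ can be found in polynomial time.*

**Proof.** Let the columns of $D$ be the short basis of $\{a\in\mathbb Z^{k'}:Ua\in B^\top\mathbb Z^d\}$. Then $\Psi=D^\top U^\top B^{-1}$ is an integer matrix. The dual of this lattice is

$$D^{-\top}\mathbb Z^{k'}=\mathbb Z^{k'}+U^\top B^{-1}\mathbb Z^d .$$

So there is an integer matrix $E$ such that $U^\top B^{-1}E-D^{-\top}$ is integral.

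Fix $b\in\mathbb Z^d$ and put $b'=b-E\Psi b$. Since $D^{-\top}\Psi=U^\top B^{-1}$, the vector $U^\top B^{-1}b'$ is integral.

By property 1 for $B^\top$, for any $z\in\mathbb Z^d$ we can write $s'z=Ua+B^\top z'$ with $a,z'$ integral. Then

$$s'z^\top B^{-1}b'=a^\top U^\top B^{-1}b'+z'^\top b'\in\mathbb Z .$$

As $z$ is arbitrary, $s'b'\in B\mathbb Z^d$. Hence

$$\Lambda b\equiv\Lambda E\Psi b\pmod{B\mathbb Z^d}.$$

Since $s$ divides $\Lambda$, property 1 for $B$ gives an integer matrix $F$ whose columns satisfy $\Lambda E\equiv WF$ modulo $B\mathbb Z^d$. Reduce the columns of $F$ by the short basis of $\mathcal R_W$, so that its entries are at most $kR^{11}$.

Now $\Lambda b-WF\Psi b\in B\mathbb Z^d$ for every $b$. Take $K=FD^\top$, whose entries are at most $kk'R^{22}\le R^{24}$. All steps are integer linear algebra. ∎

**Proof of Theorem 3.** Put $N=\beta Y/\Lambda$.

*Accuracy.* The matrices $W$ and $U$ have norm at most $d\le R$, and $\|K\|\le R^{25}$. Hence

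$$\|WKU^\top B^{-1}\|/\Lambda\le1/R,\qquad\|Y\|/\Lambda\le4M^{-3}.$$

Since $\beta A=B-I$,

$$AN-I=-\frac{WKU^\top B^{-1}}\Lambda-\frac Y\Lambda .$$

The norm of the right side is at most $1/R+4M^{-3}\le1/M$.

*Storage.* Store $\Lambda$, $K$ and the positions of the ones in $W$ and $U$. The matrix $K$ has at most $(d/T)^2$ entries of $O(T\log M)$ bits. The positions take $O(d\log d\log M)$ bits.

*Application.* For admissible $b$, the vector $Yb$ is integral and $\|Yb\|_\infty\le R^{34}$. It is therefore determined by its residue modulo $R^{35}=\beta^{70T}$. Since $B$ is invertible modulo this number, we may compute, in that ring,

$$z=B^{-1}b,\qquad c=KU^\top z,\qquad Yb=B^{-1}(\Lambda b-Wc).$$

By Lemma 1, the first and last steps take $70T$ products each. The sparse matrices cost $O(d\log M)$ additions of $O(T\log M)$-bit numbers. The matrix $K$ costs at most $(d/T)^2$ multiplications of such numbers, or $\tilde O(d^2/T)$ bit operations.

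The claim on set-up time follows from Lemmas 4 and 5. ∎

## 4.4 Fast Set-Up

Lattice reduction is expensive. We can avoid it by making the group cyclic and using dense generators, at the price of slower solves.

**Theorem 4.** *Let $A$ be $M$-bounded with $m$ nonzero entries, where $M\ge256$. There is a randomized set-up that takes $\tilde O(md)$ bit operations and stores $\tilde O(d^{3/2})$ bits besides $A$. With probability at least $2/3$, it allows a $1/M$-solution to be found for every admissible $b$ in $\tilde O(m\sqrt d+d^{1.626})$ bit operations.*

In this section, redefine

$$\beta=M^{10},\qquad B=I+\beta H+\beta^2A,\qquad H_{ij}=h_{i+j-1},$$

where the $h_l$ are independent and uniform in $\{0,\dots,M^6-1\}$. Products with the Hankel matrix $H$ take $\tilde O(d)$ bit operations.

The absolute row and column sums of $B$ are at most $\Gamma=2M^{22}$. Write $B=\beta^2(A+E)$. Then $\|E\|\le2M^{-3}$, so $\|(A+E)^{-1}\|\le2M$ and $\|B^{-1}z\|_\infty\le\|z\|_\infty$ for all $z$. The leading principal minors $\Delta_j$ of $B$ are odd and at most $\beta^{3d}$ in modulus. Put $\Delta_0=1$.

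**Lemma 6.** *With probability at least $1/3$, $\gcd(\Delta_{d-1},\Delta_d)=1$.*

**Proof.** Modulo an odd prime $p$, each $h_l$ takes any given residue with probability at most $1/p+M^{-6}$.

*Primes $p\le M^4$.* Suppose $p$ divides both minors. Then $B$ or $B^\top$ has a nonzero null vector modulo $p$ with last coordinate zero. This is clear if the corank is at least two. In corank one, the adjugate is a product of the two null vectors, and its last diagonal entry is $\Delta_{d-1}$.

For a fixed $x\not\equiv0$, the coordinates of $Bx$ depend triangularly on $d$ of the variables $h_l$. So $Bx\equiv0$ has probability at most $(1/p+M^{-6})^d\le1.01p^{-d}$, and likewise for $B^\top$. There are at most $p^{d-1}/(p-1)$ lines with last coordinate zero. The total over these primes is at most

$$2.02\sum_{p\ge3}\frac1{p(p-1)}\le2.02(1-\ln2)<0.62 .$$

*Primes $p>M^4$.* If such a prime divides both minors, then for some $j\ge2$ it divides $\Delta_{j-1}$ and $\Delta_j$ but not $\Delta_{j-2}$. Condition on $h_1,\dots,h_{2j-3}$. This fixes $\Delta_{j-2}$ and $\Delta_{j-1}$, and the latter has at most $3d\log_2\beta\le M^2$ prime factors.

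Modulo each relevant factor, $\Delta_j$ is a quadratic in $h_{2j-2}$ with leading coefficient $-\beta^2\Delta_{j-2}\ne0$. It vanishes with probability at most $4M^{-4}$. The total over $j$ and $p$ is at most $4/M\le1/64$. ∎

**Proof of Theorem 4.** Put $k=\lceil\sqrt d\rceil$ and $P=\lceil4d/k\rceil$, so that $4d\le kP\le5d$.

*Set-up.* Run Lemma 1 from $r=e_d$ for $7d$ steps, once with $B$ and once with $B^\top$. For $0\le j\le k$, store the respective remainders $w_j$ and $u_j$ after $jP$ steps. Their entries are at most $2\Gamma$.

The last coordinates of the digits give $e_d^\top B^{-1}e_d=\Delta_{d-1}/\Delta_d$ modulo $\beta^{7d}$. Rational reconstruction (A6) recovers this fraction in lowest terms as $a/\Delta$, with $\Delta>0$. Store $a$, $\Delta$ and $H$.

Assume the event of Lemma 6. Then $\Delta=|\det B|$. The map $\varphi(z)=\Delta\,e_d^\top B^{-1}z$ sends $e_d$ to the unit $a$ modulo $\Delta$. It therefore induces an isomorphism from $\mathbb Z^d/B\mathbb Z^d$ to $\mathbb Z/\Delta\mathbb Z$.

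*Step 1: compute $\varphi(b)$.* By (1), $u_j-\beta^Pu_{j+1}=B^\top X_j$ for some $X_j\in[0,\beta^P)^d$, which we do not store. Compute $z=B^{-1}b\bmod\beta^{P+1}$. Then

$$X_j^\top b\equiv(u_j-\beta^Pu_{j+1})^\top z\pmod{\beta^{P+1}} .$$

This determines $X_j^\top b$, whose modulus is less than $\beta^{P+1}/2$. Telescoping gives

$$\varphi(b)\equiv\Delta\sum_{j<k}\beta^{jP}X_j^\top b\pmod{\beta^{kP}} .$$

This in turn determines $\varphi(b)$, since $|\varphi(b)|\le M\beta^{3d}$.

*Step 2: find the remainder.* Put $\Lambda=\beta^{P+3}$. Expand the residue of $a^{-1}\beta^{kP}\Lambda\varphi(b)$ modulo $\Delta$ as $\sum_{j=1}^kc_j\beta^{(k-j)P}$, with $0\le c_j<\beta^P$. Put $e=\sum_jc_jw_j$.

By (1), $\beta^{jP}\varphi(w_j)\equiv a\pmod\Delta$. Hence $\varphi(e)\equiv\Lambda\varphi(b)$, that is, $\Lambda b-e\in B\mathbb Z^d$. Moreover $\|e\|/\Lambda\le2k\Gamma\sqrt d/\beta^3\le M^{-5}$.

*Step 3: divide.* The integer vector $y=B^{-1}(\Lambda b-e)$ satisfies $\|y\|_\infty\le2M\Lambda$. So $P+4$ steps of Lemma 1 determine it. The vector $x=\beta^2y/\Lambda$ satisfies $(A+E)x=b-e/\Lambda$.

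For $b\ne0$, it follows that $\|x\|\le4M\|b\|$ and $\|Ax-b\|\le9M^{-2}\|b\|$. Rounding $x$ to multiples of $M^{-5}$ leaves a $1/M$-solution.

*Cost.* The set-up takes $O(d)$ products, and a solve takes $O(\sqrt d)$. After splitting $z$ and the $c_j$ into digits, forming all $u_j^\top z$ and forming $e$ are two matrix multiplications. Each has one dimension $d$ and two dimensions $O(\sqrt d)$, and costs $\tilde O(d^{1.626})$ by (A6). The remaining work is $\tilde O(d^{3/2})$.

Finally, build three independent copies, and return an answer that passes a direct check of the residual. The success probability is at least $1-(2/3)^3>2/3$. ∎

For $m=\tilde O(d)$, this solves $d^{0.374}$ adaptively chosen systems in the total time $\tilde O(d^2)$ that [Kel26] gives for one.

# 5. Conclusion and Future Work

Every sparse matrix has an inversion matrix of subquadratic size and cost, with polylogarithmic dependence on the condition number. For general matrices accessed through products $Aq$, the product of storage and query count is $\tilde\Theta(d^2)$. Several questions remain.

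**Positive definite matrices.** We prove $\tilde\Omega(\min\{\sqrt Q,d/\sqrt S\})$, while the known upper bound is now $\tilde O(\min\{\sqrt Q,d^2/S\})$. We have not closed this gap.

**Set-up time.** Can sparse systems have both $\tilde O(d^2)$ set-up and $\tilde O(d^{3/2})$ solves? Can the generators of Lemma 4 be found efficiently when $T\ll\sqrt d$?

**Inexact products.** The constructions need exact products with an integer matrix. This is available whenever the entries can be read and rounded. We do not know the trade-off when the products themselves carry rounding errors.

**Beyond quadratics.** Is there an analogue of Theorem 3 for general smooth strongly convex functions whose linear term is revealed after the set-up?

# Appendix A. Background

**(A1) Smoothing** [MR07, Lemma 3.3; Reg09, Claim 3.8]. Suppose a lattice $\mathcal L$ of rank $r$ contains $r$ independent vectors of length at most $\lambda$, and $\eta\ge\lambda\sqrt{\ln(2r(1+1/\delta))/\pi}$. Then, for every $x$ in its span,

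$$\sum_{v\in\mathcal L}e^{-\pi\|v-x\|^2/\eta^2}\in(1\pm\delta)\,\eta^r/\det\mathcal L .$$

**(A2) Gaussian matrices** [Ede88, Sza91, DS01]. A standard Gaussian $d\times d$ matrix $G$ satisfies $\|G\|\le3\sqrt d$ and $\|G^{-1}\|\le d$ with probability $1-o(1)$. The same norm bound holds if $G$ has fewer columns. A Gaussian $n\times2n$ matrix has $\sigma_{\min}\ge1$ with probability tending to one as $n\to\infty$.

There is an absolute constant $c_1\in(0,1)$ such that, for $n\le d/2$, the $(n+1)$-st smallest eigenvalue of $GG^\top$ is at least $8c_1n^2/d$. The failure probability is $O(e^{-\Omega(n^2)})$.

**(A3) Least singular value.** A standard Gaussian $r\times r$ matrix satisfies $\Pr[\sigma_{\min}^2\ge x]\le e^{-rx/2}$. To see this, shift all variables by $x$ in the Wishart density, which is proportional to $\prod_i\lambda_i^{-1/2}e^{-\lambda_i/2}\prod_{i<j}|\lambda_i-\lambda_j|$.

**(A4) Random subspaces.** Let $\Pi$ project onto a uniformly random subspace of dimension at most $d/8$, and let $n\le d/8$. For an absolute constant $c_0>0$,

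$$\Pr\Big[\sum_{j\le n}\|\Pi e_j\|^2\ge n/2\Big]\le e^{-c_0dn}.$$

The square root of the sum is a $1$-Lipschitz function on $SO(d)$ with mean at most $\sqrt{n/8}$. So this follows from concentration on $SO(d)$ [Mec19, Theorem 5.17].

**(A5) Lattices.** Let $\mathcal L$ have rank $k$ and successive minima $\lambda_1\le\dots\le\lambda_k$. Then $\lambda_k(\mathcal L)\lambda_1(\mathcal L^*)\le k$ [Ban93], and $\mathcal L$ has a basis of length at most $k\lambda_k$. In polynomial time, LLL finds a basis of length at most $2^{k/2}\lambda_k$ whose first vector has length at most $2^{k/2}\lambda_1$ [LLL82]. Hermite and Smith forms with their multipliers, and hence solutions of linear Diophantine systems, are computable in polynomial time [KB79].

**(A6) Arithmetic.** Integer multiplication, division and modular inversion take nearly linear time [GG13]. So does recovering a fraction with numerator and denominator at most $X$ from its residue modulo an integer greater than $2X^2$ that is coprime to the denominator [PW04].

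The product of an $n\times n^2$ matrix and an $n^2\times n$ matrix, or any permutation of these dimensions, takes $O(n^{3.2517})$ arithmetic operations [LU18]. For integer entries, the bit cost is larger by a factor polynomial in their length and in $\log n$.
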